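\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\m}[1]{\langle #1\rangle_r}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Fact}{Fact}

\begin{document}

\begin{center}
{\LARGE\bf A Bloch theorem for the subspace inequality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract.}
Consider holomorphic discs in $\C^N$ that satisfy the inequality of Schmidt's subspace theorem. We prove that a sequence of such discs is normal as soon as its centres converge outside a fixed finite union of hyperplanes. Hence, in every dimension, the open varieties that satisfy the degeneracy criterion of Ru and Vojta are Kobayashi hyperbolic modulo a proper subvariety. By the same method, the complement of the Fermat hypersurface of degree $d>m(m+1)$ in $\mathbb P^m$ is taut modulo the closure of its entire curves.
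\end{center}

\section{Introduction}

Let $U$ be a complex manifold. A \emph{disc} in $U$ is a holomorphic map $f:\D\to U$ from the unit disc, and $f(0)$ is its \emph{centre}. A sequence of discs is \emph{normal} if a subsequence converges locally uniformly to a disc in $U$. The Kobayashi--Royden pseudometric is
$$K_U(x,\xi)=\inf\{1/\lambda \ |\ \lambda>0,\ \text{some disc } f \text{ has } f(0)=x,\ f'(0)=\lambda\xi\}.$$
Let $Z\subset U$ be closed. We say that $U$ is \emph{hyperbolic modulo $Z$} if $K_U$ dominates a Hermitian metric near each point of $U\setminus Z$. The Kobayashi pseudodistance then separates any two distinct points that are not both in $Z$. We say that $U$ is \emph{taut modulo $Z$} if a sequence of discs $f_n$ is normal whenever $f_n(a_n)\to x\in U\setminus Z$ with $a_n\to a\in\D$. This is the stronger property.

Either property forces every entire curve, that is, every nonconstant holomorphic map $\C\to U$, to lie in $Z$. When $U$ is compact and $Z$ is empty, the converse is Brody's theorem \cite{Brody}. His argument fails when $Z$ is not empty, because the entire curve produced by rescaling may fall into $Z$ although the centres of the discs stay far from it. Lang's conjecture \cite{Lang}, in its logarithmic form, predicts that a variety of log general type is hyperbolic modulo a proper subvariety. The problem of passing from degeneracy of entire curves to this conclusion is known as the Bloch principle \cite[\S3]{McQ1}.

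The model result is that of Bloch \cite{Bloch} and Cartan \cite{Cartan1}: the complement of $m+2$ hyperplanes in general position in $\mathbb P^m$ is taut modulo the diagonal hyperplanes (see \cite{KK}). Saleur \cite{Saleur} extended it to the almost complex projective plane. McQuillan \cite{McQ2} established the principle for surfaces, using Duval's refinement of Brody's lemma \cite{Duval}. In higher dimension, Yamanoi \cite{Yam} proved it for subvarieties of semi-abelian varieties.

Many degeneracy theorems use no map to a semi-abelian variety. They rest on Cartan's second main theorem \cite{Cartan2}, either with truncated counting functions \cite{Toda,Green} or in the form that corresponds to Schmidt's subspace theorem \cite{Vojta}. The second approach was developed by Corvaja and Zannier \cite{CZ}, Levin \cite{Levin} and Autissier \cite{Aut}, and given a general form by Ru and Vojta \cite{RV}. As far as we know, the Bloch principle was not known for these theorems in dimension at least three. Our main result is the following.

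\begin{Theo}\label{main}
Let $V$ be a nonzero space of linear forms on $\C^N$ and let $\B$ be a finite set of bases of $V$. There is a finite union $Z$ of hyperplanes, each defined by a form in $V$, with the following property. Let $\varepsilon,C>0$ and let $F_n:\D\to\C^N$ be discs such that
\begin{equation}\label{sub}
\min_{B\in\B}\ \prod_{\ell\in B}|\ell(F_n)|\le C\,(1+\|F_n\|)^{-\varepsilon}\quad\text{on }\D .
\end{equation}
If $F_n(0)$ converges to a point of $\C^N\setminus Z$, then $(F_n)$ is normal.
\end{Theo}

Let $X$ be a smooth projective variety. For a big divisor $L$ and a nonzero effective divisor $D$, put
$$\beta(L,D)=\frac1{\vol L}\int_0^\infty\vol(L-tD)\,dt .$$
Effective divisors \emph{intersect properly} if any $j$ of them meet in codimension at least $j$.

\begin{Cor}\label{cRV}
Let $D_1,\dots,D_q$ be nonzero effective divisors on $X$ that intersect properly. Suppose that $\sum_i\beta(L,D_i)D_i-L$ is big for some big divisor $L$. Then $U=X\setminus\bigcup D_i$ is hyperbolic modulo a proper Zariski closed subset. If the $D_i$ are ample, $U$ is taut modulo such a subset.
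\end{Cor}

\begin{Cor}\label{cAut}
If $\dim X=m\ge2$, the complement of $q\ge2m$ ample divisors that intersect properly is taut modulo a proper Zariski closed subset.
\end{Cor}

Under these hypotheses, the degeneracy of entire curves is due to Ru--Vojta and to Autissier respectively. Our second theorem extends the normality criterion of Bloch and Cartan, which is the case $d_i=\infty$, to functions with multiple zeros.

\begin{Theo}\label{mult}
Let $p\ge2$, and let $d_1,\dots,d_p\in\{1,2,\dots,\infty\}$ satisfy $\sum_i1/d_i<1/(p-1)$. Let $F_n:\D\to\C^p$ be discs whose components add up to $1$, and suppose that every zero of the $i$-th component has multiplicity at least $d_i$. Assume that $F_n(0)\to y\in\C^p$, where $\sum_{i\in I}y_i\neq0$ whenever $2\le\#I\le p-1$. Then $(F_n)$ is normal.
\end{Theo}

\begin{Cor}\label{cF}
If $d>m(m+1)$, the complement $U$ of $\{z_0^d+\dots+z_m^d=0\}$ in $\mathbb P^m$ is taut modulo
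$$Z=\bigcup_{2\le\#I\le m}\Big\{\sum_{i\in I}z_i^d=0\Big\},$$
and $Z\cap U$ is the closure of the union of the entire curves of $U$.
\end{Cor}

Indeed, the functions $z_i^d/\sum_jz_j^d$ define a finite morphism from $U$ to $\C^{m+1}$. After an automorphism of $\D$ sending $0$ to $a_n$, Theorem \ref{mult} applies with $p=m+1$ and $d_i=d$, and gives tautness. In particular all entire curves lie in $Z$. Conversely, let $z\in U$ satisfy $\sum_{i\in I}z_i^d=0$, with these $z_i$ not all zero. Multiplying the $z_i$, $i\in I$, by $t\in\C$ gives an entire curve of $U$ through $z$.

The bound on $d$ is the one in Green's theorem on entire curves \cite{Green}. For $m\ge2$ this variety has finite fundamental group, so all its morphisms to semi-abelian varieties are constant.

The Bloch principle in general remains open. Our method needs many regular functions, so it says nothing about compact varieties. Nor do we claim that the exceptional set in Corollaries \ref{cRV} and \ref{cAut} is the smallest possible.

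Both theorems are proved by contradiction, as is the theorem of \cite{Saleur}. There the centres of a non-normal sequence are kept off the exceptional divisor, Jensen's formula bounds the equation of this divisor from below, and a limit of the discs is shown to violate that bound. The last step uses the negative self-intersection of the exceptional curves, which has no counterpart here. The new ingredient is that the centre can be moved, because Jensen's lower bound survives along most Brownian paths. This allows us to rescale as in Brody's lemma without falling into the exceptional divisor (Section 3). The limit is a system of subharmonic functions on the whole plane, and it obeys the same rules as an entire curve (Section 4). A Wronskian then gives the contradiction (Section 5).

Several other ideas are borrowed. The selection of a point of nearly minimal scale is that of \cite{Brody,Zal}, and the use of Brownian motion in value distribution theory goes back to Davis and Carne (see \cite{Carne}). Subharmonic limits of holomorphic curves are due to Eremenko and Sodin \cite{ES}. That a small Wronskian yields an approximate linear relation is an idea of Bloch and Cartan. The exceptional set comes from the slope filtration of Faltings and W\"ustholz \cite{FW}.

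\section{Preliminaries}

This section collects standard facts on subharmonic functions, Brownian motion and filtered vector spaces, and recalls the inequality of Ru and Vojta. We write $D(z,r)$ for the disc of centre $z$ and radius $r$, and $\m{\varphi}$ for the mean of $\varphi$ on the circle $|\zeta|=r$.

\subsection{Subharmonic functions}\label{subh}

Let $u_n$ be subharmonic functions on discs exhausting $\C$, locally uniformly bounded above. Either $u_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic function $u$. Along such a subsequence, Hartogs' lemma gives $\limsup\max_Ku_n\le\max_Ku$ for every compact $K$ \cite[\S3.2]{Hor}. If $u\not\equiv-\infty$ is subharmonic on $\C$, its means $\m u$ are finite and nondecreasing. They tend to infinity if $u$ is nonnegative and nonconstant.

Let $L_n\to\infty$, and let $G_n$ be holomorphic functions such that, for each $t$, $|G_n|\le e^{C(t)L_n}$ on $D(0,t)$ for large $n$. Suppose that $\sup_{D(0,1/2)}|G_n|\ge e^{-CL_n}$. By Jensen's formula, $G_n$ has $O(L_n)$ zeros in each fixed disc. We need two consequences.
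\begin{enumerate}
\item[(a)] There is a circle $|\zeta|=t_n\in[1,2]$ on which $|G_n|\ge e^{-C'L_n}$. This is Cartan's minimum modulus estimate \cite[Lecture 11]{BLevin}.
\item[(b)] For each $j$, $L_n^{-1}\log^+|G_n^{(j)}/G_n|\to0$ in measure on every disc. Indeed, by the Poisson--Jensen formula, $|G_n^{(j)}/G_n|$ is bounded on $D(0,t)$ by a constant times $(L_n+\sum_a|\zeta-a|^{-1})^j$, where $a$ runs over the zeros in $D(0,2t)$. The sum has $L^1$ norm $O(L_n)$.
\end{enumerate}

\subsection{Brownian motion}\label{brown}

We refer to \cite{Bass}. Let $b_t$ be planar Brownian motion started at $z$. Its exit time from $D(z,r)$ has expectation $r^2/2$. If $g$ is subharmonic near $\overline{D(z,r)}$ and $\tau$ is a stopping time not exceeding this exit time, then
\begin{equation}\label{jensen}
\mathbb E\,g(b_\tau)\ge g(z).
\end{equation}
This is the form of Jensen's inequality that we shall use.

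We also use two consequences of Beurling's projection theorem.
\begin{enumerate}
\item[(c)] For $0<\theta<1$ there is $c=c(\theta)>0$ such that $b_t$ meets any given arc joining $D(z,\theta r)$ to $\partial D(z,r)$, before leaving $D(z,r)$, with probability at least $c$.
\item[(d)] Let $\Gamma\subset D(0,1)$ be a continuum of diameter at least $1/20$. Its harmonic measure in $D(0,3)\setminus\Gamma$, seen from any point of $D(0,1)\setminus\Gamma$, is at least an absolute constant $c_0>0$.
\end{enumerate}

\subsection{Flags and slopes}\label{flags}

Let $V$ and $\B$ be as in Theorem \ref{main}, and let $h=\dim V$. From now on $\B$ denotes the finite set of all orderings of the given bases. For $B=(\ell_{B,1},\dots,\ell_{B,h})$, let $V_{B,i}$ be the span of the first $i$ forms.

Let $\kk$ be a field containing $\C$ and let $E$ be a subspace of $V\otimes\kk$. Put
$$J_B(E)=\{i\ |\ E\cap(V_{B,i}\otimes\kk)\neq E\cap(V_{B,i-1}\otimes\kk)\}.$$
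This set has $\dim E$ elements and increases with $E$. The family $(J_B(E))_{B\in\B}$ is the \emph{type} of $E$. A nonzero subspace of $V$ is \emph{rigid} if no other subspace of $V$ has the same type. There are finitely many types, hence finitely many rigid subspaces.

Given real weights $c_{B,1}\le\dots\le c_{B,h}$ for each $B$, define
$$\deg E=\sum_{B\in\B}\ \sum_{i\in J_B(E)}c_{B,i}.$$

\begin{Lem}\label{HN}
For any such weights there are a rigid subspace $E\subset V$ and a number $\mu\le(\deg V)/h$ such that $\deg E=\mu\dim E$, and $\deg K\ge\mu\dim K$ for every subspace $K$ of $V\otimes\kk$.
\end{Lem}

\begin{proof}
Let $\mu$ be the minimum of $\deg E/\dim E$ over the nonzero subspaces of $V$. Summation by parts gives
$$\deg E=\sum_B\Big(c_{B,h}\dim E-\sum_{i<h}(c_{B,i+1}-c_{B,i})\dim(E\cap V_{B,i})\Big).$$
Hence $\deg(E+E')+\deg(E\cap E')\le\deg E+\deg E'$. So the sum of two subspaces that attain the minimum also attains it, and there is a largest such subspace $E$. A subspace of the same type attains the minimum and has the same dimension, so it equals $E$. Thus $E$ is rigid.

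The subspaces of a given type form a locally closed subvariety of a complex Grassmannian. If it has a $\kk$-point, it has a complex point. This proves the inequality for $K$.
\end{proof}

\subsection{The inequality of Ru and Vojta}

\begin{Theo}[\cite{RV}]\label{RVth}
Let $L$ be big on $X$, and let $D_1,\dots,D_q$ be nonzero effective divisors that intersect properly, with $\beta(L,D_i)>1$ for all $i$. Let $\sigma$ be the canonical section of $\mathcal O(\sum D_i)$. There are an integer $\nu\ge1$, a nonzero subspace $V_0\subset H^0(X,\nu L)$, a number $\kappa>\dim V_0$ and finitely many bases $B$ of $V_0$ such that, for smooth metrics,
$$\min_B\prod_{\psi\in B}\|\psi\|\le C\|\sigma\|^{\kappa\nu}\quad\text{on }X.$$
\end{Theo}

This is the bound $\operatorname{Nev}_{\rm bir}(L,\sum D_i)\le\max_i\beta(L,D_i)^{-1}$ on the birational Nevanlinna constant, written with Weil functions. It is the algebraic part of the proof of their General Theorem, and does not involve holomorphic curves.

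\section{Construction of a limit away from the exceptional divisor}

Let $s$ be any polynomial on $\C^N$. Let $F_n:\D\to\C^N$ be discs with $F_n(0)\to y$ and $s(y)\ne0$. Suppose that $(F_n)$ is not normal. Put
$$v_n=\tfrac12\log(1+\|F_n\|^2),\qquad g_n=\log|s(F_n)|.$$
Both functions are subharmonic, $v_n$ is smooth and nonnegative, and $g_n\le C_1\max(1,v_n)$ for a constant $C_1>0$. By Montel's theorem we may extract a subsequence and choose $\theta<1$ so that $\sup_{D(0,\theta^3)}v_n\to\infty$. After discarding finitely many terms, fix $L_*\ge1$ with $v_n(0)<L_*$ and $g_n(0)\ge-L_*$ for all $n$.

This section proves the following version of Brody's lemma.

\begin{Prop}\label{rescale}
After extraction, there are $z_n\in\D$, $\rho_n\to0$, $L_n\ge1$ and a constant $A$ such that the maps $\widehat F_n(\zeta)=F_n(z_n+\rho_n\zeta)$ are defined on discs exhausting $\C$ and satisfy:
\begin{enumerate}
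\item[(i)] $|s(\widehat F_n(0))|\ge e^{-AL_n}$;
\item[(ii)] for each $t$, $\|\widehat F_n\|\le e^{C(t)L_n}$ on $D(0,t)$ for large $n$.
\end{enumerate}
Moreover one of the following holds.
\begin{enumerate}
\item[(I)] $L_n$ is bounded, and $\widehat F_n$ converges to a nonconstant entire map.
\item[(II)] $L_n\to\infty$, and $(2L_n)^{-1}\log(1+\|\widehat F_n\|^2)$ converges in $L^1_{loc}(\C)$ to a nonconstant subharmonic function.
\end{enumerate}
\end{Prop}

\subsection{Moving the centre}

We drop the index $n$ in this paragraph. Let $c=c(\theta)\le1$ be as in \ref{brown}(c), and put $A=2(C_1+1)/c$. For $L\ge L_*$, let $\Omega_L$ be the component of $\{v<L\}$ containing $0$.

A pair $(z,L)$, with $z\in\D$ and $L\ge L_*$, is \emph{good} if $z\in\overline{\Omega_L}$ and $g(z)\ge-AL$. Its \emph{scale} is
$$\rho(z,L)=\operatorname{dist}\big(z,\{v\ge2L\}\big)\in(0,\infty].$$
The pair $(0,L_*)$ is good. The next lemma says that if $v$ is very large near a good pair, then there is a good pair of much smaller scale nearby.

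\begin{Lem}\label{move}
Let $(z,L)$ be good and let $\overline{D(z,r)}\subset\D$. Let $k$ be an integer with $2/\sqrt{ck}<1-\theta$. If $v>2^kAL$ at some point of $D(z,\theta^2r)$, there is a good pair $(z',L')$ with
$$|z'-z|<\theta r,\qquad\rho(z',L')\le\frac{2r}{\sqrt{ck}}.$$
\end{Lem}

\begin{proof}
Put $M_j=2^jAL$ for $0\le j\le k$. Run a Brownian motion $b_t$ from $z$. Let $\sigma$ and $\sigma'$ be its exit times from $D(z,\theta r)$ and $D(z,r)$, and let $\tau_j$ be the first time at which $v(b_t)=M_j$.

By the maximum principle, $\{v>M_k\}$ contains an arc from $D(z,\theta^2r)$ to $\partial D(z,\theta r)$. So $\mathbb P(\tau_j<\sigma)\ge c$ for every $j$. When $\tau_j<\sigma$, the point $b_{\tau_j}$ lies in $\overline{\Omega_{M_j}}$, because $z\in\Omega_{M_j}$ and the path stays in $\{v<M_j\}$ before $\tau_j$.

Let $\tau=\min(\tau_j,\sigma)$. The random variable $C_1M_j-g(b_\tau)$ is nonnegative. By \eqref{jensen}, its expectation is at most $C_1M_j+AL\le(C_1+1)M_j$. Markov's inequality gives
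$$\mathbb P\big(g(b_\tau)<-AM_j\big)\le(C_1+1)/A=c/2 .$$
Hence the event
$$\mathcal E_j=\{\tau_j<\sigma\ \text{ and }\ (b_{\tau_j},M_j)\text{ is good}\}$$
has probability at least $c/2$.

Put $\eta=2r/\sqrt{ck}$ and suppose that every good pair $(z',L')$ with $|z'-z|<\theta r$ has scale greater than $\eta$. On $\mathcal E_j$, let $\tau_j'$ be the first time after $\tau_j$ at which the path leaves $D(b_{\tau_j},\eta)$. For $j<k$ we have $\tau_j'\le\tau_{j+1}$, since $M_{j+1}=2M_j$. We also have $\tau'_j\le\sigma'$, since $\eta<(1-\theta)r$. So the intervals $[\tau_j,\tau'_j)$, for those $j<k$ such that $\mathcal E_j$ occurs, are disjoint and contained in $[0,\sigma']$. By the strong Markov property,
$$\frac{r^2}2=\mathbb E\,\sigma'\ge\sum_{j<k}\mathbb P(\mathcal E_j)\,\frac{\eta^2}2\ge\frac{kc\eta^2}4=r^2,$$
which is absurd.
\end{proof}

\subsection{Choice of the scale}

We now prove Proposition \ref{rescale}. Apply Lemma \ref{move} to $(0,L_*)$ with $r=\theta$. The integer $k$ can be taken to tend to infinity with $n$. So there are good pairs, with points in $D(0,\theta^2)$, whose scales $\delta_n$ tend to $0$. Put $R_n=\delta_n^{-1/2}$.

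Fix a large $n$ and start from this pair. Whenever the current pair has scale $\rho$, and some good pair at distance at most $R_n\rho$ has scale less than $\rho/2$, move to that pair. The total displacement is at most $2R_n\delta_n$, which tends to $0$, so we stay in $D(0,\theta)$. The process stops, because $v_n$ is Lipschitz on compact sets and the scales are therefore bounded below. We end at a good pair $(z_n,L_n)$, of scale $\rho_n\le\delta_n$, such that
\begin{equation}\label{min}
\rho(z',L')\ge\rho_n/2\quad\text{for every good pair with }|z'-z_n|\le R_n\rho_n .
\end{equation}
Assertion (i) holds because the pair is good.

For (ii), fix $t$ and put $r=t\rho_n/\theta^2$. Choose $k=k(t)$ so large that $2/\sqrt{ck}<1-\theta$ and $2r/\sqrt{ck}<\rho_n/2$. For large $n$, Lemma \ref{move} and \eqref{min} force $v_n\le2^kAL_n$ on $D(z_n,t\rho_n)$.

Put $\widehat v_n(\zeta)=v_n(z_n+\rho_n\zeta)$. By construction,
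\begin{equation}\label{norm}
\widehat v_n(0)\le L_n,\qquad\max_{|\zeta|\le1}\widehat v_n=2L_n .
\end{equation}
If $L_n$ has a bounded subsequence, then (ii), Montel's theorem and \eqref{norm} give case (I).

Suppose now that $L_n\to\infty$. After extraction, $\widehat v_n/L_n$ converges in $L^1_{loc}$ to a subharmonic function $u\ge0$. It remains to show that $u$ is not constant.

First, $\Omega_{L_n}$ is not contained in $D(z_n,\rho_n/10)$ once $L_n\ge2L_*$. Otherwise $0$ would lie in this disc, and it would be within $\rho_n/5$ of $\partial\Omega_{L_n}$, where $v_n=L_n\ge2L_*$. The good pair $(0,L_*)$ would then contradict \eqref{min}. Since $\Omega_{L_n}$ is connected and $z_n$ lies in its closure, there is a continuum $\Gamma_n\subset D(0,1)$, of diameter at least $1/20$, on which $\widehat v_n\le L_n$.

Assume that $u$ is a constant $a$. Hartogs' lemma and \eqref{norm} give $a\ge2$, and $\widehat v_n/L_n\le a+o(1)$ on $D(0,3)$. By \ref{brown}(d) and the two-constants theorem,
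$$\widehat v_n/L_n\le c_0+(1-c_0)a+o(1)\quad\text{on }D(0,1).$$
Thus $a\le c_0+(1-c_0)a$, that is, $a\le1$. This contradiction proves the proposition. \qed

\section{The limit behaves like an entire curve}

We describe cases (I) and (II) in a common language. In each case we define a field $\kk\supset\C$, a $\kk$-algebra $\R$ with a $\kk$-linear derivation, an element $F\in\R^N$, and a subharmonic function $u[G]\not\equiv-\infty$ on $\C$ for each nonzero $G\in\R$. We put $u[0]=-\infty$.

\subsection{Notation}

In case (I), $\kk=\C$, $\R$ is the ring of entire functions, $F=\lim\widehat F_n$ and $u[G]=\log|G|$. We put $u=\frac12\log(1+\|F\|^2)$.

In case (II), fix a nonprincipal ultrafilter on $\mathbb N$. All limits in $n$ are taken along it. Consider the sequences $(G_n)$ of holomorphic functions, on discs exhausting $\C$, such that for each $t$ we have $|G_n|\le e^{C(t)L_n}$ on $D(0,t)$ for large $n$. Such a sequence is \emph{negligible} if
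$$L_n^{-1}\log\sup_{D(0,1/2)}|G_n|\to-\infty .$$
By the three circles theorem, the same then holds on every disc. Let $\R$ be the ring of all these sequences modulo the negligible ones. Differentiation acts on $\R$, by Cauchy's estimates.

Let $\kk\subset\R$ consist of the classes of sequences of constants. It is a field, a version of A.~Robinson's field of asymptotic numbers: a non-negligible sequence of constants satisfies $|c_n|\ge e^{-CL_n}$ on a set of the ultrafilter, so it can be inverted.

If $G=(G_n)$ is not negligible, then by \ref{subh} the functions $L_n^{-1}\log|G_n|$ converge in $L^1_{loc}$ to a subharmonic function $u[G]$. It depends only on the class of $G$. Finally, $F$ is the class of $(\widehat F_n)$, and $u$ is the limit given by Proposition \ref{rescale}.

In both cases:
\begin{itemize}
\item $u[GG']=u[G]+u[G']$, and $u[c]$ is a finite constant for $c\in\kk^\times$;
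\item $u[G+G']\le\max(u[G],u[G'])+\log2$ almost everywhere;
\item $u=\max_iu[F_i]^++O(1)$ almost everywhere, where $F_i$ are the components of $F$;
\item $T(r):=\m u$ tends to infinity;
\item $s(F)\ne0$ in $\R$, by Proposition \ref{rescale}(i).
\end{itemize}
Below, $O(1)$ denotes a quantity bounded independently of the point and of $r\ge1$. The notation $o(T)$ refers to $r\to\infty$ outside a set of finite measure. That set includes the null set of radii for which an almost everywhere inequality fails on a positive part of the circle.

\subsection{Wronskians}

Let $G_1,\dots,G_q\in\R$ be linearly independent over $\kk$, and let $W$ be their Wronskian. Another basis of the same $\kk$-space has Wronskian $cW$ with $c\in\kk^\times$, so $u[W]$ changes only by a constant.

\begin{Fact}\label{f1}
$W\ne0$.
\end{Fact}

\begin{proof}
This is classical in case (I). In case (II), let $W_j$ be the Wronskian of $G_1,\dots,G_j$. Suppose that some $W_j$ is negligible, and take $j$ minimal. Then $j\ge2$. We work with representatives and omit the index $n$.

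By \ref{subh}(a) there is a circle $\gamma$, of radius between $1$ and $2$, on which $|W_{j-1}|\ge e^{-CL_n}$. Near $\gamma$, define functions $a_1,\dots,a_{j-1}$ by
$$\sum_{i<j}a_iG_i^{(l)}=G_j^{(l)}\qquad(0\le l\le j-2).$$
Differentiating gives
$$\sum_{i<j}a_i'G_i^{(l)}=0\quad(l<j-2),\qquad\sum_{i<j}a_i'G_i^{(j-2)}=W_j/W_{j-1}.$$
By Cramer's rule, $|a_i|\le e^{C'L_n}$ and $|a_i'|\le e^{C'L_n}|W_j|$ on $\gamma$.

Fix $\zeta_0\in\gamma$ and put $c_i=a_i(\zeta_0)$. These sequences define elements of $\kk$. On $\gamma$,
$$\Big|G_j-\sum_{i<j}c_iG_i\Big|=\Big|\sum_{i<j}(a_i-c_i)G_i\Big|\le e^{C''L_n}\sup_\gamma|W_j| .$$
By the maximum principle, $G_j-\sum c_iG_i$ is negligible. This contradicts linear independence.
\end{proof}

\begin{Fact}\label{f2}
Suppose that each $G_i$ is an affine function of $F$ with complex coefficients. Then $u[W]\le\sum_iu[G_i]+e$ almost everywhere, where $e\ge0$ and $\m e=o(T)$.
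\end{Fact}

\begin{proof}
The quotient $W/\prod G_i$ is a polynomial in the $G_i^{(j)}/G_i$. In case (I) apply the lemma on the logarithmic derivative. (If $F$ is a polynomial map, these quotients are bounded at infinity.) In case (II), \ref{subh}(b) gives the inequality with $e=0$.
\end{proof}

\begin{Fact}\label{f3}
Suppose that all zeros of $G_i$ have multiplicity at least $d_i$. In case (II) this refers to the terms of a representative. Then, for almost every $r\ge1$,
$$\m{u[W]}\ge\sum_i\Big(1-\frac{q-1}{d_i}\Big)\m{u[G_i]}-O(1).$$
\end{Fact}

\begin{proof}
At a point where $G_i$ vanishes to order $o_i$, the Wronskian vanishes to order at least $\sum_i(o_i-q+1)^+\ge\sum_i(1-\frac{q-1}{d_i})o_i$. Hence
$$\log|W|-\sum_i\Big(1-\frac{q-1}{d_i}\Big)\log|G_i|$$
extends to a subharmonic function. In case (II), divide by $L_n$ and pass to the limit in $L^1_{loc}$. The means of a subharmonic function are nondecreasing, which gives the inequality.
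\end{proof}

\section{Reaching a contradiction}

\subsection{The subspace inequality}

We prove Theorem \ref{main}. Choose a nonzero form in each rigid subspace of $V$. Let $s$ be the product of these forms and of all the forms in the bases of $\B$, and put $Z=\{s=0\}$. Note that $Z$ does not depend on $\varepsilon$ or $C$.

Suppose that $(F_n)$ satisfies the hypotheses and is not normal, and apply Sections 3 and 4. Since $s(F)\ne0$, every factor $\ell$ of $s$ satisfies $\ell(F)\ne0$. Put $u_{B,i}=u[\ell_{B,i}(F)]$.

Inequality \eqref{sub} passes to the limit. So we can choose measurably, for almost every $\zeta$, an ordered basis $B=B(\zeta)$ such that
\begin{equation}\label{lim}
u_{B,1}(\zeta)\le\dots\le u_{B,h}(\zeta),\qquad\sum_iu_{B,i}(\zeta)\le-\varepsilon u(\zeta)+O(1).
\end{equation}

\smallskip
\emph{A Wronskian for each rigid subspace.} Let $E$ be rigid, and let $K_E$ be the kernel of the map $E\otimes\kk\to\R$, $\ell\mapsto\ell(F)$. Since $E$ contains a factor of $s$, we have $\dim K_E<\dim E$. Let $W_E$ be the Wronskian of a basis of the image. By Fact \ref{f1}, $w_E=u[W_E]$ is subharmonic and not identically $-\infty$. In particular
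\begin{equation}\label{low}
\m{w_E}\ge-O(1)\qquad(r\ge1).
\end{equation}

For $B\in\B$ and $i\in J_B(E)\setminus J_B(K_E)$, choose a form $\lambda_{B,i}\in E\cap V_{B,i}$ that is not in $V_{B,i-1}$. Together with an echelon basis of $K_E$, these forms have distinct leading indices, so they make up a basis of $E\otimes\kk$. Hence, for each $B$, the $\lambda_{B,i}(F)$ form a basis of the image.

Where $B(\zeta)=B$, the ordering in \eqref{lim} gives $u[\lambda_{B,i}(F)]\le u_{B,i}+O(1)$. Fact \ref{f2} then yields, almost everywhere,
\begin{equation}\label{up}
w_E(\zeta)\le\sum_{i\in J_B(E)\setminus J_B(K_E)}u_{B,i}(\zeta)+e(\zeta)+O(1),\qquad B=B(\zeta),
\end{equation}
with $\m e=o(T)$. There are finitely many pairs $(E,B)$, so the error terms in \eqref{low} and \eqref{up} can be taken independent of them.

\smallskip
\emph{Choice of the subspace.} For a large non-exceptional radius $r$, define weights
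$$c_{B,i}=\m{u_{B,i}\,\mathbf 1_{\{B(\zeta)=B\}}} .$$
They are finite and nondecreasing in $i$. By \eqref{lim}, $\deg V\le-\varepsilon T(r)+O(1)<0$. Let $E$ and $\mu<0$ be given by Lemma \ref{HN}. Averaging \eqref{up} over the circle gives
\begin{align*}
\m{w_E}&\le\deg E-\deg K_E+o(T)\\
&\le\mu\,(\dim E-\dim K_E)+o(T)\le-\frac\varepsilon hT(r)+o(T).
\end{align*}
Since $T(r)\to\infty$, this contradicts \eqref{low}. \qed

\subsection{Multiple zeros}

We prove Theorem \ref{mult}. Let $s(y)$ be the product of the sums $\sum_{i\in I}y_i$ with $2\le\#I\le p-1$. Suppose that $(F_n)$ is not normal, and apply Sections 3 and 4. Put $F_0=-1$, $d_0=\infty$ and $u_i=u[F_i]$, so that $F_0+\dots+F_p=0$ in $\R$. The nonzero $F_i$ satisfy the hypothesis of Fact \ref{f3}; in case (I) this follows from Hurwitz's theorem.

Choose non-exceptional radii tending to infinity along which every ratio $\m{u_i^+}/T(r)$ converges. Let $S$ be the set of indices for which the limit is $0$, and let $S'$ be its complement. Then $0\in S$. The set $S'$ is not empty, because $u=\max_iu_i^++O(1)$.

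The sum $\sum_{i\in S'}F_i$ is not zero. If $\#S'=1$, this holds by the definition of $S'$. If $\#S'=p$, the sum is $1$. Otherwise it is a factor of $s(F)$.

So the $\kk$-spans of $(F_i)_{i\in S}$ and $(F_i)_{i\in S'}$ have a nonzero intersection. Extract a basis from each family. Their union is dependent, and a minimal dependent subfamily $(F_i)_{i\in I}$ of it meets both $S$ and $S'$. Put $q=\#I-1\le p$ and fix $j\in I\cap S$.

Any $q$ of the $F_i$, $i\in I$, form a basis of the same space. Let $w=u[W]$, where $W$ is the Wronskian of $(F_i)_{i\in I\setminus\{j\}}$, and let $M=\max_{i\in I}u_i$. Applying Fact \ref{f2} to each of these bases gives
$$\m w+\m M\le\sum_{i\in I}\m{u_i}+o(T).$$
Fact \ref{f3} gives
$$\m w\ge\sum_{i\in I\setminus\{j\}}\Big(1-\frac{q-1}{d_i}\Big)\m{u_i}-O(1).$$
Put $\alpha=(p-1)\sum_i1/d_i<1$. Subtracting, we get
$$\m M\le\m{u_j}+\alpha\m{M^+}+o(T).$$
Now $\m{u_j^+}=o(T)$, and $\m{u_j}$ is bounded below, so $\m{|u_j|}=o(T)$. As $M\ge u_j$, we have $\m{M^+}\le\m M+o(T)$. Therefore $(1-\alpha)\m{M^+}=o(T)$. This means that $I\subset S$, which contradicts the choice of $I$. \qed

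\subsection{Complements of divisors}

\begin{proof}[Proof of Corollary \ref{cRV}]
Bigness is an open condition, so there are rational numbers $0<a_i<\beta(L,D_i)$ such that $\Delta-L$ is big, where $\Delta=\sum a_iD_i$. We have $\beta(aL,bD)=(a/b)\beta(L,D)$. After multiplying $L$ and the $a_i$ by a common integer, we may assume that the $a_i$ are integers and that $\Delta-L$ has a nonzero section $t$. Then $\Delta$ is big, and $\beta(L,a_iD_i)>1$ for all $i$.

Apply Theorem \ref{RVth} to the divisors $a_iD_i$. The space $V=(t/\sigma)^\nu V_0$ consists of regular functions on $U$. It has finitely many bases $B$ such that
$$\min_B\prod_{\varphi\in B}|\varphi|\le C\|\sigma\|^{(\kappa-\dim V)\nu}\quad\text{on }U .$$
Choose $\nu'\ge\nu$ such that a basis of $\sigma^{-\nu'}H^0(X,\nu'\Delta)$ defines a morphism $\Phi:U\to\C^N$ that embeds a nonempty Zariski open set $U_0$. The elements of $V$ are linear forms in $\Phi$, and $1+\|\Phi\|\le C\|\sigma\|^{-\nu'}$. So $\Phi\circ f$ satisfies \eqref{sub} for every disc $f$ in $U$, with constants independent of $f$.

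Let $Z$ be given by Theorem \ref{main}. The set $Z_U=\Phi^{-1}(Z)\cup(U\setminus U_0)$ is a proper Zariski closed subset of $U$, because $Z$ is defined by nonzero elements of $V$. If $x\notin Z_U$, Theorem \ref{main} bounds $(\Phi\circ f)'(0)$ for all discs $f$ centred near $x$. Since $\Phi$ is an immersion at $x$, the manifold $U$ is hyperbolic modulo $Z_U$.

If the $D_i$ are ample, we can take $\Phi$ to be a closed embedding. Theorem \ref{main}, applied after an automorphism of $\D$, then gives tautness modulo $Z_U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cAut}]
We use the weights of Levin and Autissier. Among the positive real $a_i$ for which $L=\sum a_iD_i$ satisfies $L^m=1$, choose those that maximize $\prod a_i$. By Lagrange multipliers, $a_iL^{m-1}\!\cdot D_i=1/q$ for each $i$. Siu's inequality \cite[Theorem 2.2.15]{Laz} gives
$$\vol(L-ta_iD_i)\ge1-mt/q .$$
The inequality is strict for small $t>0$, because $L-ta_iD_i$ is then ample and $L^{m-2}\!\cdot D_i^2>0$. Integrating, we get $\beta(L,a_iD_i)>q/2m\ge1$.

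By continuity and homogeneity we may take the $a_i$ to be integers. Then $\sum_i\beta(L,D_i)D_i-L=\sum_i(\beta(L,D_i)-a_i)D_i$ is ample, and Corollary \ref{cRV} applies.
\end{proof}

\end{document}
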